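\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\sC}{\mathsf C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator*{\av}{av}
\DeclareMathOperator{\dist}{dist}

\title{Gaussian coupling and the critical temperature of Kac--Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We locate the critical point of the Ising model with a smooth Kac interaction of range $\gamma^{-1}$. In two dimensions we prove that $\beta_c=1+(\pi D)^{-1}\gamma^2\log(1/\gamma)+O(\gamma^2)$, where $D$ is the variance of the interaction profile. A lower bound of this order is due to Cassandro, Marra and Presutti, while the best upper bound known to us was $1+\gamma^{1/9-\epsilon}$. In dimensions $d\geq3$ we obtain the correction of order $\gamma^d$. The interaction need not be reflection positive or positive definite.

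The proof couples the Hubbard--Stratonovich field to a Gaussian field by means of the Bou\'e--Dupuis variational formula. The difference field is regular uniformly in $\gamma$, and this determines the free energy up to an error smaller than the cost of an interface.

As an application, we find the size of the spontaneous magnetisation just outside the critical window.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Model and main result}

We study ferromagnetic Ising models on $\Z^d$, $d\geq2$, whose interaction is weak and has a long range. Fix a radial function $\cK\in C_c^\infty(\R^d)$ with $\cK\geq0$, $\cK(0)>0$ and $\int\cK=1$, and let $D=\int x_1^2\,\cK(x)\,dx$. For $\gamma>0$ set
\[
\kappa(x)=\frac{\cK(\gamma x)}{\sum_{y\in\Z^d}\cK(\gamma y)},\qquad x\in\Z^d .
\]
The Kac--Ising model in a finite set $\Lambda\subset\Z^d$, with free boundary condition, is the probability measure $\ip{\cdot}_\Lambda$ on $\{-1,1\}^\Lambda$ with weights
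\[
\exp\Big(\frac\beta2\sum_{x,y\in\Lambda}\kappa(x-y)\sigma_x\sigma_y\Big).
\]
We write $m^*(\beta)$ for the magnetisation of the infinite volume plus state, and $\beta_c(\gamma)=\inf\{\beta\colon m^*(\beta)>0\}$.

As $\gamma\to0$ the free energy converges to that of mean field theory \cite{LP}, whose critical point is $\beta=1$. The convergence $\beta_c(\gamma)\to1$ was proved by Cassandro and Presutti \cite{CP} and by Bovier and Zahradn\'ik \cite{BZ}. The latter work gives $\beta_c\leq1+\gamma^{a}$ for every $a<d/((2d+2)(d+1))$, that is, for $a<1/9$ in two dimensions.

The true shift is expected to be much smaller. Near $\beta=1$ the magnetisation fluctuates like a $\phi^4$ field, and the shift should be the Wick counterterm of this field, which in $d=2$ contains a logarithm. See \cite{LBB,PRV} for the predictions in the physics literature. Cassandro, Marra and Presutti \cite{CMP95,CMP97} proved the corresponding lower bound, $\beta_c>1+a\gamma^2\log(1/\gamma)$ for every $a$ below the predicted constant. On a torus, and with $\beta$ shifted by the counterterm, convergence to the $\phi^4_2$ model was proved by Mourrat and Weber \cite{MW} for the dynamics and by Hairer and Iberti \cite{HI} in equilibrium. These finite volume results do not locate $\beta_c$. To our knowledge, an upper bound on $\beta_c$ of the predicted order has remained open.

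Our main result gives this upper bound, with the sharp constant, and reduces the error on both sides to $O(\gamma^2)$. Let
\begin{equation}\label{eq:beta1}
\beta_1(\gamma)=
\begin{cases}
1+\dfrac{1}{\pi D}\,\gamma^2\log\dfrac1\gamma, & d=2,\\[2ex]
1+\gamma^d\displaystyle\sum_{k\geq1}\cK^{*k}(0), & d\geq3.
\end{cases}
\end{equation}

\begin{theorem}\label{thm:main}
If $d=2$, there is $C=C(\cK)$ such that for all sufficiently small $\gamma$
\[
|\beta_c(\gamma)-\beta_1(\gamma)|\leq C\gamma^2 .
\]
If $d\geq3$, then $\beta_c(\gamma)=\beta_1(\gamma)+o(\gamma^d)$ as $\gamma\to0$.
\end{theorem}

We comment on the two cases. In $d=2$ the error has the order of the window in which the $\phi^4_2$ model appears in \cite{MW,HI}. One expects $\gamma^{-2}(\beta_c-\beta_1)$ to converge to a constant determined by $\cK$ and the critical point of $\phi^4_2$. We do not prove this. In $d\geq3$, first order asymptotics were obtained by Bricmont and Fontaine \cite{BF} for a special Kac interaction to which the infrared bound applies, and for $d>4$ the lace expansion is available \cite{Sa}. The main new content of the second statement is therefore the case of general kernels in $d=3,4$.

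The key idea comes from the work of Barashkov, Gunaratnam and Hofstetter \cite{BGH}, which builds on \cite{BG}. They write the $\mathcal P(\phi)_2$ field as a Gaussian free field plus a difference field. The difference field is the integrated minimiser of the Bou\'e--Dupuis variational problem, so the cost of the minimiser controls its regularity uniformly in the cut-off. In \cite{BGH} this is used to study the maximum of the field on the unit torus. We apply it to the Hubbard--Stratonovich field of the Kac--Ising model, with $\gamma$ as the cut-off and with estimates that are uniform in the volume. The Gaussian part produces the shift \eqref{eq:beta1}. The difference field is governed by a classical double well functional.

Two further points need attention. First, $\kappa$ need not be positive definite, so the Hubbard--Stratonovich field is complex and only yields an upper bound on the partition function. For the matching lower bound we sample the spins one at a time so that they imitate the Gaussian field. Second, free energy estimates do not by themselves give long range order. We deduce it from a coarse graining of the random cluster model, in the spirit of Pisztora \cite{Pi}.

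\subsection{Application to the spontaneous magnetisation}

The same estimates show that the mean field law $m^*\approx\sqrt{3(\beta-1)}$ holds much closer to the critical point than $\beta_1-1$, provided that the distance is measured from $\beta_1$.

\begin{theorem}\label{thm:magn}
The ratio
\[
\frac{m^*(\beta_1(\gamma)+A\gamma^d)}{\sqrt{3A\gamma^d}}
\]
tends to $1$ as $\gamma\to0$, for every $A>0$, if $d\geq3$. If $d=2$, its lower and upper limits as $\gamma\to0$ both tend to $1$ as $A\to\infty$.
\end{theorem}

The lower bound on $\beta_c$ in Theorem \ref{thm:main} will follow from the upper bound on $m^*$ and the inequality
\begin{equation}\label{eq:DT}
m^*(\beta)\geq\sqrt{1-(\beta_c/\beta)^2},\qquad\beta>\beta_c .
\end{equation}
It holds for all translation invariant ferromagnetic pair interactions of finite range and is due to Duminil-Copin and Tassion \cite[Theorem 2.1]{DT}; see \cite{ABF} for the original mean field bound.

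\subsection{Notation}

Let $A>0$, with $A\geq1$ if $d=2$. From now on
\begin{equation}\label{eq:param}
\begin{gathered}
t=A\gamma^d,\qquad G(x)=\sum_{k\geq1}(1-t)^k\kappa^{*k}(x),\qquad g=G(0),\\
\beta=1+g+t,\qquad s=\frac{1-t}{\beta},\qquad m=\sqrt{3t}.
\end{gathered}
\end{equation}
Let $n$ be the power of two with $1\leq n\gamma\sqrt t<2$. It plays the role of the correlation length. A \emph{cell} is a cube $nz+\{0,\dots,n-1\}^d$ with $z\in\Z^d$. Unless stated otherwise, $\Lambda$ is a cube which is a union of cells.

We always take $\gamma$ small depending on $A$. Constants $C$ depend only on $d$ and $\cK$. The symbol $o(\cdot)$ refers to the limit
\[
\gamma\to0,\quad\text{followed by }A\to\infty\text{ if }d=2,
\]
and is uniform in $\Lambda$. In this limit
\begin{equation}\label{eq:large}
t^2n^d\geq t^{2-d/2}\gamma^{-d}\to\infty .
\end{equation}
Put $\bar g=\gamma^d\log(1/\gamma)$. A quantity is \emph{negligible} if it is bounded by $C_A\gamma^{2d+1/2}$. Negligible quantities are $o(t^2)$, and $\bar g^{5/2}$ is an example.

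We write $\av$ for an average over a finite set, $|\cdot|$ for the Euclidean norm, and $\preceq$ for the order on symmetric matrices. The matrix $\kappa_\Lambda$ has entries $\kappa(x-y)$, $x,y\in\Lambda$. For $u\in\R^\Lambda$, extended by zero, let
\[
M(u)=\sum_xu_x,\qquad
\cE(u)=u\cdot(1-\kappa_\Lambda)u=\frac12\sum_{x,y\in\Z^d}\kappa(x-y)(u_x-u_y)^2 .
\]
Throughout, $b$ and $\tau$ are parameters with $0\leq b\leq t^{3/2}$ and $0\leq\tau\leq t/|\Lambda|$, and all estimates are uniform in them. We set
\[
J=\beta\kappa_\Lambda-\tau\one\one^T,\qquad
Z_\Lambda(b,\tau)=2^{-|\Lambda|}\sum_{\sigma\in\{-1,1\}^\Lambda}e^{\frac12\sigma\cdot J\sigma+bM(\sigma)} .
\]

\section{Green function estimates and the regularity of Wick powers}

\subsection{The Kac kernel}

Let $\hat\kappa(p)=\sum_x\kappa(x)e^{ip\cdot x}$ for $p\in[-\pi,\pi]^d$. By Poisson summation, $\hat\kappa(p)=\hat\cK(p/\gamma)+O(\gamma^N)$ for every $N$. Since $\cK$ is radial, $\hat\cK$ is an average of values of the Bessel function $J_0$, whose minimum is $-0.402\ldots$ Together with a Taylor expansion at $p=0$ this gives, with $q=|p|/\gamma$,
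\begin{equation}\label{eq:fourier}
\begin{gathered}
\hat\kappa\geq-0.41,\qquad\int|\hat\kappa|\,dp\leq C\gamma^d,\qquad1-\hat\kappa(p)\geq C^{-1}(q^2\wedge1),\\
1-\hat\kappa(p)=\tfrac12(D+O(\gamma))q^2+O(q^4).
\end{gathered}
\end{equation}
Define $\fg(r)=\gamma^2\log(2+n/(1+r))$ if $d=2$, and $\fg(r)=\gamma^d/(1+\gamma r)$ if $d\geq3$.

\begin{lemma}\label{lem:green}
We have $0\leq G(x)\leq C\fg(|x|)\leq C\bar g$. Moreover,
\begin{equation}\label{eq:g}
1+g=
\begin{cases}
\beta_1-(2\pi D)^{-1}\gamma^2\log A+O(\gamma^2),&d=2,\\
\beta_1+o(\gamma^d),&d\geq3.
\end{cases}
\end{equation}
For every cube $Q$ of side $r\geq\gamma^{-1}$, every $f\in\R^Q$ and $p\in\{1,2\}$,
\begin{equation}\label{eq:poincare}
\sum_{x\in Q}|f_x-\av_Qf|^p\leq C(\gamma r)^p\sum_{x,y\in Q}\kappa(x-y)|f_x-f_y|^p .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:fourier}, $\sup\kappa^{*k}\leq\int|\hat\kappa|^k\leq C\gamma^dk^{-d/2}$. A walk that reaches $x$ in $k\geq2$ steps covers distance $|x|/2$ in one of the two halves of its time. Chebyshev's inequality therefore gives
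\[
\kappa^{*k}(x)\leq C\gamma^dk^{-d/2}\min\big(1,k(\gamma|x|)^{-2}\big),
\]
and this also holds for $k=1$ by compact support. Summing over $k$ proves the bound on $G$.

For $d\geq3$, \eqref{eq:g} follows by dominated convergence in the sum over $k$. For $d=2$ we use
\[
g=\int\frac{(1-t)\hat\kappa}{1-(1-t)\hat\kappa}\,\frac{dp}{(2\pi)^2}.
\]
The region $q>1$ contributes $O(\gamma^2)$. For $q\leq1$ the integrand equals $(1+O(\gamma))(t+Dq^2/2)^{-1}+O(1)$. Hence $g=(2\pi D)^{-1}\gamma^2\log(1/t)+O(\gamma^2)$.

Finally, $\kappa\geq\gamma^d/C$ on a ball of radius $1/(C\gamma)$. Divide $Q$ into boxes with sides comparable to $\gamma^{-1}$, so small that this lower bound holds between any two points of equal or adjacent boxes. The right-hand side of \eqref{eq:poincare} then controls the oscillation of $f$ in each box, and the differences between averages over adjacent boxes. Now apply the usual discrete Poincar\'e inequality to these averages.
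\end{proof}

In particular $1-s=g+2t+O(\bar g^2)$.

\subsection{Covariances}

We have
\begin{equation}\label{eq:precision}
1-sJ=t+(1-t)(1-\kappa_\Lambda)+s\tau\one\one^T\succeq t .
\end{equation}
Let $\kappa^\pm$ be the kernels whose Fourier transforms are the positive and negative parts of $\hat\kappa$, so that $\kappa=\kappa^+-\kappa^-$. Define
\[
\sC=J(1-sJ)^{-1},\qquad\sC^Y=\beta\kappa^-_\Lambda+\tau\one\one^T,\qquad\sC^X=\sC+\sC^Y,
\]
and denote their diagonal entries by $c_x$, $c^Y_x$ and $c^X_x$. Let $G_\Lambda=\sum_{k\geq1}(1-t)^k\kappa_\Lambda^k$ and
\[
\vartheta_x=1-s-2t-c_x .
\]

\begin{lemma}\label{lem:cov}
The following hold.
\begin{enumerate}
\item[(a)] $0\preceq\sC^Y\preceq0.42$, $|\sC^Y(x,y)|\leq C\gamma^d$ and $\sum_y\sC^Y(x,y)^2\leq C\gamma^d$.
\item[(b)] $0\preceq\sC^X\preceq s^{-1}(1-sJ)^{-1}$.
\item[(c)] $0\leq G_\Lambda(x,y)\leq G(x-y)$ and $|s\sC(x,y)-G_\Lambda(x,y)|\leq1/(tn^d)$. If $\tau=0$, then $s\sC=G_\Lambda$.
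\item[(d)] $|\vartheta_x|\leq C\fg(\dist(x,\Lambda^c))+C/(tn^d)+C\bar g^2$. In particular, the average of $\vartheta^2$ over any cell of $\Lambda$ is $o(t^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two claims in (a) follow from \eqref{eq:fourier}, and the third from $(\sC^Y)^2\preceq\sC^Y$. For (b), note that
\[
\sC^X=\beta\kappa^+_\Lambda+sJ^2(1-sJ)^{-1}=s^{-1}(1-sJ)^{-1}-s^{-1}+\sC^Y .
\]
For (c), let $R=1+G_\Lambda$, so that $0\leq R\one\leq1/t$ entrywise. By the formula for a rank one perturbation,
\[
1+s\sC=(1-sJ)^{-1}=R-\frac{s\tau(R\one)(R\one)^T}{1+s\tau\,\one\cdot R\one},
\]
and the entries of the last term are at most $\tau/t^2\leq1/(tn^d)$. Decomposing a walk at its first exit from $\Lambda$ gives $0\leq g-G_\Lambda(x,x)\leq\max_{z\notin\Lambda}G(z-x)$, which proves the pointwise bound in (d). The average of $\fg(\dist(\cdot,\Lambda^c))^2$ over a cell is $O(\gamma^4)=O(t^2/A^2)$ if $d=2$. It is $o(\gamma^{2d})$ if $d\geq3$, because $\gamma n\to\infty$. Finally, $1/(tn^d)=o(t)$ by \eqref{eq:large}.
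\end{proof}

\subsection{Regularity estimates on Wick powers}

We use a dyadic version of a Besov norm of negative regularity. Fix a cell $Q$. For $f\in\R^Q$ and $0\leq j\leq\log_2n$, let $f^{(j)}$ be obtained by averaging $f$ over each dyadic subcube of side $2^{-j}n$. Put
\[
\|f\|_Q=\max_j2^{-j/6}\max_{x\in Q}|f^{(j)}_x| .
\]
Let $X$ be a centred Gaussian field with covariance $\sC^X$. Its Wick powers are $X_x$, $\wick{X_x^2}=X_x^2-c_x^X$ and $\wick{X_x^3}=X_x^3-3c_x^XX_x$.

\begin{lemma}\label{lem:wick}
Let $\Xi$ be one of the fields $t^{-k/2}\wick{X^k}$, $k=1,2,3$, or $t^{-3/2}(2t+\vartheta)X$. Then $\E\|\Xi\|_Q^8=o(1)$, uniformly over the cells $Q\subset\Lambda$.
\end{lemma}

\begin{proof}
Let $\epsilon_j^2=\max_x\E(\Xi^{(j)}_x)^2$. We use $\E[\wick{X_x^k}\,\wick{X_y^k}]=k!\,\sC^X(x,y)^k$ and Lemma \ref{lem:cov}.

If $d=2$, then $|\sC^X(x,y)|\leq CA^{-1}t\log(2+n/(1+|x-y|))$ and $|2t+\vartheta_x|\leq Ct\log(2+n/\dist(x,\Lambda^c))$. The $k$-th power of either logarithm has average at most $C_k(1+j)^k$ over a cube of side $2^{-j}n$. Hence $\epsilon_j^2\leq CA^{-1}(1+j)^3$.

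If $d\geq3$, then $|\sC^X|/t$ and $|\vartheta|/t$ are bounded by $C_A$, so $\epsilon_j\leq C_A$. For fixed $j$, the side $r=2^{-j}n$ satisfies $\gamma r\to\infty$. By Lemma \ref{lem:cov}(c), the average of $|\sC(x,y)|$ over pairs of points in such a cube is $o(\gamma^d)$. By (a) and Cauchy--Schwarz, that of $|\sC^Y(x,y)|$ is at most $(C\gamma^d/r^d)^{1/2}=o(\gamma^d)$. Thus $\epsilon_j\to0$ for every fixed $j$.

In both cases Gaussian hypercontractivity gives, for $p=12d$,
\[
\E\|\Xi\|_Q^p\leq C\sum_j2^{dj}2^{-pj/6}\epsilon_j^p=o(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:pair}
Let $N\geq1$, and let $P\in\R^Q$ satisfy
\[
\av_Q|P|\leq N^{3/4},\qquad\av_{x\in Q}\sum_{y\in Q}\kappa(x-y)|P_x-P_y|\leq\sqrt t\,N .
\]
Then $|\av_QP\Xi|\leq CN^{7/8}\|\Xi\|_Q$ for all $\Xi\in\R^Q$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:poincare} with $p=1$ in dyadic cubes of side $r\asymp2^{-j}n\vee\gamma^{-1}$. Since averaging contracts the $L^1$ norm,
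\[
\av_Q|P^{(j)}-P^{(j-1)}|\leq C\gamma r\sqrt t\,N\leq C(2^{-j}\vee\sqrt t)N\leq C2^{-j/3}N .
\]
In the last step we used $\sqrt t\leq n^{-1/3}$, which holds for small $\gamma$. The left-hand side is also at most $2N^{3/4}$. Now
\[
\av_QP\Xi=\av_QP^{(0)}\Xi^{(0)}+\sum_{j\geq1}\av_Q(P^{(j)}-P^{(j-1)})\Xi^{(j)},
\]
and $\sum_{j\geq0}2^{j/6}\min(N^{3/4},2^{-j/3}N)\leq CN^{7/8}$.
\end{proof}

\section{Gaussian representations of the Kac--Ising model}

\subsection{A complex Hubbard--Stratonovich field}

Let $Y$ be a centred Gaussian field with covariance $\sC^Y$, independent of $X$, and let $W=X+iY$.

\begin{lemma}\label{lem:HS}
We have
\[
Z_\Lambda(b,\tau)=\det(1-sJ)^{-1/2}\,\E\prod_{x\in\Lambda}\cosh(W_x+b)\,e^{-sW_x^2/2}.
\]
\end{lemma}

\begin{proof}
For $z\in\mathbb C^\Lambda$ we have $\E e^{z\cdot W}=e^{z\cdot\sC z/2}$, where the product is bilinear. Write $e^{-sW\cdot W/2}$ as the expectation of $e^{i\sqrt s\,\zeta\cdot W}$ over an independent standard Gaussian vector $\zeta$. Fubini's theorem applies because $\sC^Y\preceq0.42$. Since $1+s\sC=(1-sJ)^{-1}$ is positive definite and $\sC(1+s\sC)^{-1}=J$,
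\[
\E e^{\sigma\cdot W-sW\cdot W/2}
=\E e^{\frac12(\sigma+i\sqrt s\zeta)\cdot\sC(\sigma+i\sqrt s\zeta)}
=\det(1-sJ)^{1/2}e^{\frac12\sigma\cdot J\sigma}.
\]
Multiply by $e^{bM(\sigma)}$ and average over $\sigma$.
\end{proof}

\subsection{Coupling via the Bou\'e--Dupuis formula}

The next lemma is the form in which we use the coupling of \cite{BGH}.

\begin{lemma}\label{lem:BD}
Let $\Phi$ be a centred Gaussian vector with covariance $\mathsf S$, and let $F$ be continuous with at most quadratic growth. Then
\[
\log\E e^{F(\Phi)}\leq\sup_k\E\Big[F(\Phi+\mathsf S^{1/2}k)-\tfrac12|k|^2\Big],
\]
where the supremum is over square integrable random vectors $k$ defined jointly with $\Phi$.
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $F$ is bounded above. Write $\Phi=\mathsf S^{1/2}B_1$ for a standard Brownian motion $B$. Let $\pi$ be the law of $B_1$ tilted by $e^{F(\Phi)}$, and let $H$ be its entropy relative to the law of $B_1$. There is an adapted drift $v$ such that $B_1+\int_0^1v\sim\pi$ and $\frac12\E\int_0^1|v|^2=H$. This is F\"ollmer's drift, the optimiser in the formula of Bou\'e and Dupuis \cite{BD}; see \cite{Le}. With $k=\int_0^1v$ we obtain $\log\E e^{F(\Phi)}=\E F(\Phi+\mathsf S^{1/2}k)-H$ and $H\geq\frac12\E|k|^2$.
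\end{proof}

We call $\mathsf S^{1/2}k$ the \emph{difference field}.

\subsection{Removal of the imaginary part}

Let $U(y)=y^2/2-\log\cosh y$. This function is even, increasing on $[0,\infty)$, and comparable to $y^4\wedge y^2$. Its fifth derivative is bounded, and
\begin{equation}\label{eq:U}
\begin{gathered}
|U^{(k)}|\leq CU^{(4-k)/4}\quad(1\leq k\leq4),\qquad ay^2\leq a^2+CU(y)\quad(0\leq a\leq1),\\
|U''-y^2|\leq CU,\qquad|U'''-2y|\leq CU^{3/4},\qquad|U''''-2|\leq CU^{1/2}.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:real}
Let $\mu_x=1-s+c_x^Y$ and $V_x(y)=(1-C\gamma^d)U(y)-\frac12\mu_xy^2-by$, with $C$ large enough. Then
\begin{align*}
\log Z_\Lambda(b,\tau)\leq{}&-\tfrac12\log\det(1-sJ)-\sum_x\Big(\tfrac12(1-s)c^Y_x+\tfrac14(c^Y_x)^2\Big)\\
&+\log\E e^{-\sum_xV_x(X_x)}+o(t^2|\Lambda|).
\end{align*}
\end{proposition}

\begin{proof}
We take absolute values in Lemma \ref{lem:HS} and condition on $X$. Put
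\[
p_x=\cosh^{-2}(X_x+b),\qquad a_x=s-p_x=\tanh^2(X_x+b)-(1-s).
\]
From $|\cosh(u+iy)|^2=\cosh^2u-\sin^2y$ and $\log(1-z)\leq-z-z^2/2$ we get
\[
\log\big|\cosh(W_x+b)e^{-sW_x^2/2}\big|\leq\log\cosh(X_x+b)-\tfrac s2X_x^2+\tfrac12a_xY_x^2+\chi_{p_x}(Y_x),
\]
where $\chi_p(y)=\frac p2(y^2-\sin^2y)-\frac{p^2}4\sin^4y$. Uniformly in $p\in[0,1]$,
\begin{equation}\label{eq:chi}
\chi_p(y+h)\leq\chi_p(y)+0.6h^2+Cy^6 .
\end{equation}
To see this, note that $\chi_p(y)\leq y^2/2$, $|\chi_p(y)|\leq C(y^2\wedge y^4)$ and $|\chi_p'(y)|\leq C|y|^3$. Let $\eta$ be a small constant. If $|y|+|h|\leq\eta$, use the bound on $\chi_p'$. If $|y|\geq\eta/100$, the increment is at most $(y+h)^2/2+Cy^2\leq0.6h^2+C_\eta y^6$. In the remaining case $|h|\geq99|y|$, and the increment is at most $0.52h^2+Cy^4\leq0.6h^2$.

Apply Lemma \ref{lem:BD} to $Y$ and $F(y)=\sum_x(\frac12a_xy_x^2+\chi_{p_x}(y_x))$. The difference field $h=(\sC^Y)^{1/2}k$ satisfies $|h|^2\leq0.42|k|^2$. By \eqref{eq:chi} and $|a_x|\leq1$,
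\begin{align*}
F(Y+h)-\tfrac12|k|^2&\leq F(Y)+C\sum_xY_x^6+(aY)\cdot h+1.1|h|^2-\tfrac12|k|^2\\
&\leq F(Y)+C\sum_xY_x^6+C\big|(\sC^Y)^{1/2}(aY)\big|^2 .
\end{align*}
The last square has conditional expectation $\sum_{x,y}a_xa_y\sC^Y(x,y)^2\leq C\gamma^d\sum_xa_x^2$, by Lemma \ref{lem:cov}(a). Also $\chi_p(y)=(p/6-p^2/4)y^4+O(y^6)$, so that
\[
\E[\chi_{p_x}(Y_x)\mid X]=-\tfrac14(c_x^Y)^2+O\big(\gamma^{2d}\tanh^2(X_x+b)+\gamma^{3d}\big).
\]
Hence, up to a negligible error per site,
\[
\log\E[e^{F(Y)}\mid X]\leq\sum_x\Big(\tfrac12c_x^Y(X_x+b)^2-\tfrac12(1-s)c_x^Y-\tfrac14(c_x^Y)^2+C\gamma^dU(X_x)\Big).
\]

It remains to move $b$ into the linear term. We have
\[
\log\cosh(X_x+b)\leq\log\cosh X_x+bX_x+b|U'(X_x)|+b^2/2 .
\]
By \eqref{eq:U}, Young's inequality and $b\leq t^{3/2}$, both $b|U'(X_x)|+b^2/2$ and $c^Y_x(2b|X_x|+b^2)$ are at most $C\gamma^dU(X_x)$ plus a negligible constant. Finally, $\log\cosh y-sy^2/2=-U(y)+(1-s)y^2/2$.
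\end{proof}

\section{Two-sided estimate on the free energy}

In this section we show that, up to a constant independent of $b$ and $\tau$, the free energy is given by the classical functional
\[
\cF_{b,\tau}(u)=\tfrac12\cE(u)+\tfrac\tau2M(u)^2+\sum_{x\in\Lambda}\Big(\tfrac1{12}u_x^4-\tfrac t2u_x^2-bu_x\Big).
\]
Its mass term contains $t$ rather than $\beta-1=g+t$. This is the source of the shift. Define
\[
\Gamma(\tau)=-\tfrac12\log\det(1-sJ)+\sum_x\Big(\tfrac12(1-s)c_x-\tfrac14c_x^2\Big).
\]

\begin{proposition}\label{prop:free}
We have
\begin{align}
\log Z_\Lambda(b,\tau)&\leq\Gamma(0)-\min\cF_{b,\tau}+o(t^2|\Lambda|),\label{eq:upper}\\
\log Z_\Lambda(b,0)&\geq\Gamma(0)-\min\cF_{b,0}-o(t^2|\Lambda|).\label{eq:lower}
\end{align}
\end{proposition}

Both proofs use the following truncation.

\begin{lemma}\label{lem:trunc}
Let $\alpha\in[0.9,1]$. Neither $\cF_{b,\tau}$ nor
\[
\cF^\alpha(h)=\alpha\Big(\tfrac12\cE(h)+\tfrac\tau2M(h)^2+\sum_xU(h_x)\Big)-\sum_x\Big(\tfrac t2h_x^2+bh_x\Big)
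\]
increases when all coordinates of $h$ are truncated to $[-4\sqrt t,4\sqrt t]$. Moreover,
\[
\inf\cF^\alpha\geq\min\cF_{b,\tau}-C(1-\alpha+t)t^2|\Lambda| .
\]
\end{lemma}

\begin{proof}
Let $w$ be the truncation of $h$. Then $\cE(w)\leq\cE(h)$ and
\[
\tfrac\tau2\big(M(w)^2-M(h)^2\big)\leq\tau|M(w)|\sum_x|h_x-w_x|\leq4t^{3/2}\sum_x|h_x-w_x| .
\]
For $|y|\geq4\sqrt t$, both single site potentials increase in $|y|$ with slope at least $10t^{3/2}$. This proves the first claim. Since $U(w_x)=w_x^4/12+O(t^3)$, we have $\cF^\alpha(w)\geq\alpha\cF_{b,\tau}(w)-C(1-\alpha+t)t^2|\Lambda|$. The second claim follows because $\min\cF_{b,\tau}\leq0$.
\end{proof}

\subsection{Estimates on the difference field}

\begin{proof}[Proof of \eqref{eq:upper}]
Apply Lemma \ref{lem:BD} to the expectation in Proposition \ref{prop:real}, and let $h=(\sC^X)^{1/2}k$. By Lemma \ref{lem:cov}(b) and \eqref{eq:precision},
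\begin{equation}\label{eq:cost}
\tfrac12|k|^2\geq\tfrac s2\Big(t|h|^2+(1-t)\cE(h)+s\tau M(h)^2\Big).
\end{equation}

We expand $U(h_x+X_x)$ in $X_x$ to fourth order and drop the index $x$. By \eqref{eq:U},
\begin{align*}
\tfrac12U''(h)X^2&=\tfrac12U''(h)\wick{X^2}+\tfrac12c^Xh^2+O\big(c^XU(h)\big),\\
\tfrac16U'''(h)X^3&=\tfrac16U'''(h)\wick{X^3}+c^XhX+O\big(c^XU(h)^{3/4}|X|\big),\\
\tfrac1{24}U''''(h)X^4&=\tfrac1{12}X^4+O\big(U(h)^{1/2}X^4\big).
\end{align*}
The Taylor remainder is $O(|X|^5)$, and $\gamma^dU(h+X)\leq C\gamma^d(U(h)+X^4)$. Recall that $c^X\leq C\bar g$. By Young's inequality, the sum of all these errors is at most $C\gamma^{1/2}U(h)+\mathsf R$, where $\mathsf R$ depends only on $X$ and has negligible expectation. Since $\mu-c^X=2t+\vartheta$, we obtain
\begin{equation}\label{eq:expand}
V(h+X)\geq(1-C\gamma^{1/2})U(h)-\tfrac12(2t+\vartheta)h^2-bh+\mathsf I+\Big(\tfrac1{12}X^4-\tfrac\mu2X^2-bX\Big)-\mathsf R,
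\end{equation}
where
\[
\mathsf I=\sum_{l=1}^3\frac1{l!}U^{(l)}(h)\wick{X^l}-(2t+\vartheta)hX .
\]
The last bracket in \eqref{eq:expand} has expectation $\frac14(c^X)^2-\frac12\mu c^X$. It combines with the constant in Proposition \ref{prop:real} to give the summand of $\Gamma(\tau)$, because
\[
-\tfrac14(c^X)^2+\tfrac12(1-s+c^Y)c^X-\tfrac12(1-s)c^Y-\tfrac14(c^Y)^2=\tfrac12(1-s)c-\tfrac14c^2 .
\]

Next we bound $\mathsf I$ in a cell $Q$. Let
\[
N=1+t^{-2}\av_{x\in Q}\Big(U(h_x)+\sum_{y\in Q}\kappa(x-y)(h_x-h_y)^2\Big).
\]
Each term of $\mathsf I$ is a constant multiple of $t^2P\Xi$, where $\Xi$ is as in Lemma \ref{lem:wick} and $P$ is either $t^{-(4-l)/2}U^{(l)}(h)$ or $t^{-1/2}h$. By \eqref{eq:U},
\[
|U^{(l)}(h_x)-U^{(l)}(h_y)|\leq C|h_x-h_y|\big(U(h_x)+U(h_y)\big)^{(3-l)/4},\qquad th_x^2\leq t^2+CU(h_x).
\]
H\"older's inequality therefore shows that $P/C$ satisfies the hypotheses of Lemma \ref{lem:pair}. For fixed small $\epsilon>0$ we get
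\[
|\av_Q\mathsf I|\leq\epsilon t^2N+C_\epsilon t^2\sum_\Xi\|\Xi\|_Q^8 .
\]
Summing over the cells and using Lemma \ref{lem:wick},
\[
\E\Big|\sum_x\mathsf I_x\Big|\leq\epsilon\,\E\Big[2\cE(h)+\sum_xU(h_x)\Big]+(\epsilon+o(1))t^2|\Lambda| .
\]

By \eqref{eq:U} we also have $|\vartheta|h^2\leq\vartheta^2/\epsilon+C\epsilon U(h)$ and $(1-s)th^2\leq\epsilon(t^2+CU(h))$, and $\sum_x\vartheta_x^2=o(t^2|\Lambda|)$ by Lemma \ref{lem:cov}(d). Adding \eqref{eq:cost} and \eqref{eq:expand} thus yields
\[
\log Z_\Lambda(b,\tau)\leq\Gamma(\tau)-\inf\cF^{1-C\epsilon}+(C\epsilon+o(1))t^2|\Lambda| .
\]
Since $\epsilon$ is arbitrary, Lemma \ref{lem:trunc} gives \eqref{eq:upper} with $\Gamma(\tau)$ in place of $\Gamma(0)$.

Finally, $\det(1-sJ)$ is increasing in $\tau$. By Lemma \ref{lem:cov}(c), $c_x$ differs from its value at $\tau=0$ by $o(t)$. The derivative of $\frac12(1-s)c-\frac14c^2$ at $c=c_x$ is $t+\vartheta_x/2$. Hence $\Gamma(\tau)\leq\Gamma(0)+o(t^2|\Lambda|)$.
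\end{proof}

\subsection{Sequential sampling of the spins}

\begin{proof}[Proof of \eqref{eq:lower}]
Here $\tau=0$. Order the sites of $\Lambda$ and write the Cholesky factorisation
\[
(1-sJ)^{-1}=1+G_\Lambda=(1+T)\operatorname{diag}(v)(1+T)^T,
\]
with $T$ strictly lower triangular. Consider a Gaussian vector with this covariance, conditioned on its coordinates before $j$. The conditional covariance of the others is $1+G_{\{i\geq j\}}$. Its column with index $j$ has entries $v_j$ and $T_{ij}v_j$ for $i>j$. With $\delta_j=v_j-1$ and $q_i=\sum_jT_{ij}^2$, it follows that
\begin{equation}\label{eq:T}
0\leq\delta_j\leq g,\qquad0\leq T_{ij}\leq C\bar g,\qquad\delta_i+q_i\leq G_\Lambda(i,i)\leq g .
\end{equation}

Let $u$ minimise $\cF_{b,0}$. By Lemma \ref{lem:trunc} we may assume that $|u_i|\leq4\sqrt t$, and then $\cE(u)\leq Ct^2|\Lambda|$. We sample spins recursively. Given $\sigma_j$ and $\xi_j$ for $j<i$, let
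\[
S_i=\sum_{j<i}T_{ij}\xi_j,\qquad\rho_i=\text{the truncation of }u_i+S_i\text{ to }[-\tfrac12,\tfrac12].
\]
Sample $\sigma_i\in\{-1,1\}$ with conditional mean $\rho_i$, and set $\xi_i=\sigma_i-\rho_i$. The Gibbs variational principle and the chain rule for entropy give
\begin{equation}\label{eq:gibbs}
\log Z_\Lambda(b,0)\geq\E\Big[\tfrac12\sigma\cdot J\sigma+bM(\sigma)-\sum_iI(\rho_i)\Big],
\end{equation}
where $I(\rho)=\frac12\sum_\pm(1\pm\rho)\log(1\pm\rho)=\rho^2/2+\rho^4/12+O(\rho^6)$.

The $\xi_j$ are martingale differences with conditional variance $1-\rho_j^2$. By Hoeffding's lemma, $S_i$ and its partial sums are sub-Gaussian with variance parameter $q_i\leq C\bar g$. In particular, every moment of $\rho_i-u_i-S_i$ is smaller than any power of $\gamma$. We may therefore replace $\rho_i$ by $u_i+S_i$, and $\sigma$ by $u+(1+T)\xi$, at a negligible cost per site. In the rest of the proof we omit such errors.

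Let $S_{i,j}=\sum_{l<j}T_{il}\xi_l$. Expanding the increments of the third and fourth powers of this martingale, and using \eqref{eq:T}, we find
\begin{align*}
\E S_i^3&=\sum_j\Big(-3T_{ij}^2\,\E[S_{i,j}\rho_j^2]+T_{ij}^3\,\E\xi_j^3\Big)=O(\bar g^2),\\
\E S_i^4&\leq6\sum_jT_{ij}^2\,\E S_{i,j}^2+O(\bar g^{5/2})\leq3q_i^2+O(\bar g^{5/2}).
\end{align*}
Since $\E S_i^2\leq q_i$, this gives
\begin{equation}\label{eq:entropy}
\E I(\rho_i)\leq\tfrac12u_i^2+\tfrac12\E S_i^2+\tfrac1{12}\big(u_i^4+6u_i^2q_i+3q_i^2\big).
\end{equation}

We turn to the energy. Let $B=(1+T)^TJ(1+T)$ and $w_j=\E\xi_j^2=1-u_j^2-\E S_j^2$. Then
\[
\E[\sigma\cdot J\sigma]=u\cdot Ju+\sum_jw_jB_{jj},\qquad sB_{jj}=1-\frac1{v_j}+\sum_iT_{ij}^2\geq0 .
\]
We split the last sum in the energy into the fractions $1-s$ and $s$. We have $\sum_jv_jB_{jj}=\operatorname{tr}\sC$ and $w_j\geq(1-C\bar g)v_j$, so that
\[
\frac{1-s}2\sum_jw_jB_{jj}\geq\frac{1-s}2\sum_jc_j .
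\]
Next, $\sum_jw_j\sum_iT_{ij}^2=\sum_i\E S_i^2$ and $1-1/v_j=\log v_j-\delta_j^2/2+O(\bar g^3)$. Hence
\[
\frac s2\sum_jw_jB_{jj}\geq\sum_j\Big(\tfrac12\E S_j^2+\tfrac12\log v_j-\tfrac14\delta_j^2-\tfrac12\delta_j(u_j^2+q_j)\Big).
\]
We insert these bounds and \eqref{eq:entropy} into \eqref{eq:gibbs}. The terms $\E S_j^2$ cancel, and $\sum_j\log v_j=-\log\det(1-sJ)$. By \eqref{eq:T}, the terms containing $\delta_j$ or $q_j$ add up to
\[
-\tfrac14(\delta_j+q_j)^2-\tfrac12(\delta_j+q_j)u_j^2\geq-\tfrac14c_j^2-\tfrac12gu_j^2 .
\]
Therefore
\[
\log Z_\Lambda(b,0)\geq\Gamma(0)+\tfrac12u\cdot Ju-\tfrac12(1+g)|u|^2-\sum_j\tfrac1{12}u_j^4+bM(u)-o(t^2|\Lambda|).
\]
Finally, $u\cdot Ju=(1+g+t)|u|^2-\beta\cE(u)$ and $(\beta-1)\cE(u)=o(t^2|\Lambda|)$.
\end{proof}

\section{Concentration of the block magnetisation}

\subsection{Upper bound}

Write $M_S=\sum_{x\in S}\sigma_x$.

\begin{proposition}\label{prop:upper}
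We have $m^*(\beta)\leq(1+o(1))m$. Moreover, fix $\epsilon\in(0,1/2]$ and let $b=\epsilon t^{3/2}$. Then, for all finite sets $S\subset\Lambda'\subset\Z^d$,
\begin{equation}\label{eq:laplace}
\ip{e^{bM_S}}_{\Lambda'}\leq\exp\big((1+\epsilon+o(1))\,bm|S|\big).
\end{equation}
\end{proposition}

\begin{proof}
The pressure $p(b)=\lim_{\Lambda\uparrow\Z^d}|\Lambda|^{-1}\log Z_\Lambda(b,0)$ is convex. Its right derivative is the magnetisation $m^+(b)$ of the plus state in the external field $b$; see \cite[Chapter 3]{FV}. Let $f_b(y)=y^4/12-ty^2/2-by$. Testing with constant functions shows that $|\Lambda|^{-1}\min\cF_{b,0}\to\min f_b$ as $\Lambda\uparrow\Z^d$.

Since $f_0'(m)=0$ and $f_0''\geq2t$ on $[m,\infty)$, the minimiser of $f_{2b}$ is at most $m+b/t$. Proposition \ref{prop:free} thus gives
\[
b\,m^+(b)\leq p(2b)-p(b)\leq\min f_b-\min f_{2b}+o(t^2)\leq b(m+b/t)+o(t^2).
\]Hence $m^*\leq m^+(b)\leq(1+\epsilon+o(1))m$, which proves the first claim. For $0\leq b'\leq b$, the derivative of $\log\ip{e^{b'M_S}}_{\Lambda'}$ is the expectation of $M_S$ in the field $b'\one_S$. By Griffiths' inequality it is at most $m^+(b)|S|$. Integrating over $b'$ gives \eqref{eq:laplace}.
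\end{proof}

\subsection{Stability of the classical minimiser}

\begin{lemma}\label{lem:classical}
For every $\delta>0$ there are $\ell\in10d\,\mathbb N$ and $\theta\in(0,1]$, independent of $A$ and $\gamma$, with the following property. If $\Lambda$ has side $\ell n$ and $\tau=\theta t/|\Lambda|$, then
\[
\min\cF_{0,\tau}\geq\min\cF_{0,0}+\tfrac\tau2(1-\delta)m^2|\Lambda|^2 .
\]
\end{lemma}

\begin{proof}
Write $\cF=\cF_{0,0}$. Its single site potential is $(y^2-m^2)^2/12-m^4/12$. Taking absolute values and truncating at $m$ do not increase $\cF$. So in every cube there is a minimiser with values in $[0,m]$.

Let $v$ be such a minimiser in a cube $\Lambda'$ of side $\ell'n$, where $\ell'$ is large. Comparison with $m\min(1,\dist(\cdot,\Z^d\setminus\Lambda')/n)$ gives $\sum_{\Lambda'}(v^2-m^2)^2\leq Ct^2|\Lambda'|/\ell'$. Hence
\begin{equation}\label{eq:maxv}
\max v\geq(1-C/\sqrt{\ell'})\,m .
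\end{equation}

Let $\ell\geq4\ell'$, and let $u$ be a minimiser in $\Lambda$ with values in $[0,m]$. It is non-zero by \eqref{eq:maxv}, applied to $\Lambda$. It solves $(1-\kappa_\Lambda)u=tu-u^3/3$, and is therefore strictly positive. For $w=uf$ this equation gives the identity
\begin{equation}\label{eq:LM}
\cF(w)-\cF(u)=\frac14\sum_{x,y\in\Lambda}\kappa(x-y)u_xu_y(f_x-f_y)^2+\frac1{12}\sum_{x\in\Lambda}(w_x^2-u_x^2)^2,
\end{equation}
which is a discrete form of an identity of Lassoued and Mironescu \cite{LM}. In particular, $u$ is the only non-negative minimiser.

If $\Lambda'\subset\Lambda$, then $\cF(u\vee v)+\cF(u\wedge v)\leq\cF(u)+\cF(v)$, and $u\wedge v$ is supported in $\Lambda'$. So $u\vee v$ is a minimiser in $\Lambda$, which means that $u\geq v$. Translating $\Lambda'$, we conclude that $u\geq\max v$ on the concentric cube $\Lambda^\circ$ of side $(\ell-2\ell')n$.

Now let $w=uf$ minimise $\cF_{0,\tau}$, with $|w_x|\leq4\sqrt t$. Then
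\[
\cF(w)-\cF(u)\leq\tfrac\tau2M(u)^2\leq\tfrac32\theta t^2|\Lambda| .
\]
Let $\bar f=\av_{\Lambda^\circ}f$. By \eqref{eq:LM}, \eqref{eq:poincare} and $\gamma^2n^2t<4$,
\[
\av_{\Lambda^\circ}(f-\bar f)^2\leq C\ell^2\theta,\qquad\av_{\Lambda^\circ}(|f|-1)^2\leq C\theta .
\]
Thus $\big||\bar f|-1\big|\leq C\ell\sqrt\theta$. Together with \eqref{eq:maxv}, this yields
\[
|M(w)|\geq\big(1-C/\sqrt{\ell'}-C\ell'/\ell-C\ell\sqrt\theta\big)\,m|\Lambda| .
\]
Choose $\ell'$, then $\ell$, and then $\theta$, so that $M(w)^2\geq(1-\delta)m^2|\Lambda|^2$. The lemma follows because $\cF_{0,\tau}(w)\geq\min\cF+\frac\tau2M(w)^2$.
\end{proof}

\subsection{Existence of a large cluster}

Let $\varphi_\Lambda$ be the free random cluster measure with cluster weight $2$ and edge parameters $1-e^{-2\beta\kappa(x-y)}$, $x\neq y$. Assigning independent fair signs to its clusters produces $\ip{\cdot}_\Lambda$.

\begin{proposition}\label{prop:giant}
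For every $\eta\in(0,0.1]$ there is $\ell\in10d\,\mathbb N$ such that, for $\Lambda$ of side $\ell n$,
\[
\varphi_\Lambda\big(\text{some cluster has at least }(1-\eta)m|\Lambda|\text{ vertices}\big)\geq1-\eta/2-o(1).
\]
\end{proposition}

\begin{proof}
Let $\delta$ be small, take $\ell,\theta,\tau$ from Lemma \ref{lem:classical}, and put $\bar M=M_\Lambda/(m|\Lambda|)$. By Proposition \ref{prop:free} and Lemma \ref{lem:classical},
\[
\big\langle e^{-\frac32\theta t^2|\Lambda|\bar M^2}\big\rangle_\Lambda=\frac{Z_\Lambda(0,\tau)}{Z_\Lambda(0,0)}\leq\exp\Big(-\big(\tfrac32\theta(1-\delta)-o(1)\big)t^2|\Lambda|\Big).
\]
Since $t^2|\Lambda|\to\infty$ by \eqref{eq:large}, the event $\bar M^2\leq1-2\delta$ has probability $o(1)$. By \eqref{eq:laplace} with $\epsilon=\delta$ and spin flip symmetry, the event $|\bar M|\geq1+2\delta+y$ has probability at most $2e^{-\delta t^2|\Lambda|y}$, for all $y\geq0$. Therefore
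\[
\ip{(\bar M^2-1)^2}_\Lambda\leq C\delta^2+o(1).
\]

Let $a_1\geq a_2\geq\dots$ be the cluster sizes divided by $m|\Lambda|$, and let $\alpha=\sum_ia_i^2$. Given the clusters, the expectation of $(\bar M^2-1)^2$ equals
\[
(\alpha-1)^2+2\Big(\alpha^2-\sum_ia_i^4\Big)\geq(\alpha-1)^2+2\alpha(\alpha-a_1^2).
\]
If this is at most $\eta^2/4$, then $a_1\geq1-\eta$. By Markov's inequality, the opposite event has probability at most $C\delta^2/\eta^2+o(1)$. It remains to choose $\delta$ small.
\end{proof}

\section{Proof of the main results}

\subsection{Coarse graining}

Let $\varphi$ be the free infinite volume random cluster measure. We use three standard facts; see \cite[Chapter 4]{Gr}.
\begin{itemize}
\item Given all edges that are not contained in $\Lambda$, the configuration in $\Lambda$ dominates $\varphi_\Lambda$.
\item Assigning independent fair signs to all clusters of $\varphi$ produces the limit of $\ip{\cdot}_\Lambda$ as $\Lambda\uparrow\Z^d$.
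\item $m^*(\beta)\geq\varphi(0\leftrightarrow\infty)$.
\end{itemize}

\begin{proposition}\label{prop:magn}
With $\beta$ and $m$ as in \eqref{eq:param}, we have $m^*(\beta)=(1+o(1))m$.
\end{proposition}

\begin{proof}
The upper bound is part of Proposition \ref{prop:upper}. For the lower bound fix $\eta\in(0,0.1]$, take $\ell$ from Proposition \ref{prop:giant}, and put $L=\ell n$. For $z\in\Z^2\times\{0\}^{d-2}$ let
\[
\Lambda_z=\tfrac L{10d}\,z+\{0,\dots,L-1\}^d,
\]
and let $\Lambda_z^+$ be the concentric cube of side $(1+\frac1{5d})L$. Then $|\Lambda_z^+|\leq1.23L^d$, and $\Lambda_z^+$ contains $\Lambda_{z'}$ for each nearest neighbour $z'$ of $z$.

Call $z$ \emph{empty} if the configuration restricted to $\Lambda_z$ has no cluster with at least $(1-\eta)mL^d$ vertices. Call $z$ \emph{crowded} if two distinct clusters of the full configuration each have at least $0.9mL^d$ vertices in $\Lambda_z^+$.

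Let $z_1,\dots,z_k$ be such that the cubes $\Lambda_{z_i}^+$ are disjoint. Sufficiently far along our limit, and for all $k$, we claim that
\begin{equation}\label{eq:sparse}
\varphi(\text{all }z_i\text{ are empty})\leq\eta^k,\qquad\varphi(\text{all }z_i\text{ are crowded})\leq\eta^k .
\end{equation}
The first bound follows from Proposition \ref{prop:giant} by successive conditioning, because being empty is a decreasing event.

For the second, let $S=\bigcup_i\Lambda_{z_i}^+$ and $b=0.1t^{3/2}$. Given the clusters $\mathcal C$, the expectation of $e^{bM_S}$ is
\[
\prod_{\mathcal C}\cosh\big(b|\mathcal C\cap S|\big)\geq\prod_{i=1}^k\prod_{\mathcal C}\cosh\big(b|\mathcal C\cap\Lambda_{z_i}^+|\big).
\]
If all $z_i$ are crowded, this is at least $(\frac14e^{1.8bmL^d})^k$. On the other hand, \eqref{eq:laplace} bounds the unconditional expectation by $e^{1.5bmL^dk}$. The probability in question is thus at most $(4e^{-0.3bmL^d})^k$, and $bmL^d\to\infty$ by \eqref{eq:large}. This proves \eqref{eq:sparse}.

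Call $z$ \emph{bad} if it is empty or crowded. Let $K=10d+2$. Distinct points that are congruent modulo $K$ have disjoint cubes $\Lambda_z^+$. By \eqref{eq:sparse}, any given $k$ points are all bad with probability at most $2^{k+1}\eta^{k/(2K^2)}$. The Peierls argument on $\Z^2$ now shows that, with a probability $\pi(\eta)$ tending to $1$ as $\eta\to0$, the origin lies on an infinite nearest neighbour path of points that are not bad.

If $z$ and $z'$ are neighbours on this path, then $\Lambda_z$ and $\Lambda_{z'}$ each contain a cluster with at least $(1-\eta)mL^d$ vertices. These two are connected in the full configuration, since $z$ is not crowded. Hence at least $(1-\eta)mL^d$ vertices of $\Lambda_0$ belong to an infinite cluster. By translation invariance,
\[
m^*(\beta)\geq\varphi(0\leftrightarrow\infty)\geq\pi(\eta)(1-\eta)m .
\]
Since $\eta$ is arbitrary, the proof is complete.
\end{proof}

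\subsection{The critical point: proof of Theorems \ref{thm:main} and \ref{thm:magn}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $d=2$, fix $A$ sufficiently large. If $d\geq3$, let $A>0$ be arbitrary. By Proposition \ref{prop:magn}, $m/2\leq m^*(\beta)\leq2m$ for all small $\gamma$. The first inequality gives $\beta_c\leq\beta$. The second, together with \eqref{eq:DT}, gives $\beta_c\geq\beta\sqrt{1-12t}$. Thus
\[
|\beta_c-(1+g)|\leq CA\gamma^d .
\]
For $d=2$ the claim now follows from \eqref{eq:g}. For $d\geq3$, \eqref{eq:g} gives $\limsup_{\gamma\to0}\gamma^{-d}|\beta_c-\beta_1|\leq CA$, and we let $A\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:magn}]
Fix $\delta\in(0,1)$, and let $\beta^\pm$ be defined by \eqref{eq:param} with $(1\pm\delta)A$ in place of $A$. By \eqref{eq:g},
\[
\beta^-\leq\beta_1+A\gamma^d\leq\beta^+
\]
for all small $\gamma$, provided in $d=2$ that $A$ is large enough. Since $m^*$ is increasing in $\beta$, Proposition \ref{prop:magn} shows that the ratio in the statement lies between $\sqrt{1-\delta}-o(1)$ and $\sqrt{1+\delta}+o(1)$. Letting $\delta\to0$ completes the proof.
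\end{proof}

\end{document}
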